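\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\title{Markov Equilibria of Discounted Nonzero-sum Stochastic Games with Dominated Transitions:\\ Generic Existence and a Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
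\maketitle

\begin{abstract}
We study discounted nonzero-sum stochastic games on a general state space whose transition laws have densities with respect to one fixed measure. For every such transition law, we show that a generic payoff function admits a stationary Markov perfect equilibrium at all discount factors. We also construct a game with two players, two actions each and real-analytic data which has no Nash equilibrium in Markov strategies, even time-dependent ones. The existence proof rests on the fact that domination turns weak convergence into strong convergence.
\end{abstract}

\section{Introduction}

Consider $N$ players who control a system in discrete time. At date $t=0,1,\dots$ they observe its state $s_t\in S$ and choose simultaneously actions $a_t=(a^1_t,\dots,a^N_t)$. Player $i$ receives $u^i(s_t,a_t)$, and the next state is drawn from a law $q(\cdot\,|s_t,a_t)$. Given a discount factor $\beta\in(0,1)$, a profile of strategies $\sigma$ and an initial state $s$, the payoff of player $i$ is
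\[
J_i(s,\sigma)=\bE^\sigma_s\Big[\sum_{t\ge0}\beta^tu^i(s_t,a_t)\Big].
\]
The profile is a Nash equilibrium point (NEP) at $s$ if no player can raise this payoff by deviating alone. A strategy is \emph{Markov} if it depends only on the date and the current state, and \emph{stationary} if it depends only on the current state.

The zero-sum case goes back to Shapley \cite{Sh}. In the nonzero-sum case, stationary equilibria exist when $S$ is finite or countable \cite{Fi,Fe}. For uncountable $S$, most of the literature assumes that the transitions are \emph{dominated}: all the laws $q(\cdot\,|s,a)$ are absolutely continuous with respect to one measure. There are then stationary $\eps$-equilibria (Nowak \cite{No85}) and stationary equilibria with public randomization (Nowak and Raghavan \cite{NR}). Exact stationary equilibria have been obtained under structural conditions, such as transitions spanned by finitely many measures \cite{No03}, an additional noise component in the state (Duggan \cite{Du}), or a decomposable coarser kernel (He and Sun \cite{HS}). Levy and McLennan \cite{LM}, correcting an example of \cite{Le}, showed with an eight-player game that domination alone does not give a stationary equilibrium.

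Exact equilibria do exist when the players remember the past (Mertens and Parthasarathy \cite{MP}). With an atomless dominating measure it is enough to remember the previous state and actions (Barelli and Duggan \cite{BD}; see also Chakrabarti \cite{Ch}). If moreover the action sets are finite, the previous state is enough (Ja\'skiewicz and Nowak \cite{JN}). Markov equilibria exist when the horizon is finite \cite{Ri}. Levy \cite{Le} has an infinite-horizon game without them, but its transitions are deterministic and not dominated.

To our knowledge, this leaves two questions open for dominated transitions. Is the failure of stationary equilibria exceptional? And is there always a Markov equilibrium, at least for two players? We answer both.
\begin{itemize}
\item For every dominated, norm-continuous transition law and all compact action sets, the payoff functions which admit a stationary equilibrium for every $\beta$ contain a dense $G_\delta$ set. For finite action sets this set is also prevalent, and both statements hold in $C^k$, $k\le\infty$, if the transitions are smooth (Theorem \ref{main}). The state space and the transitions are left unchanged.
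\item There is a game with two players, two actions each, real-analytic data and densities as close to $1$ as one wishes, which has no NEP in Markov strategies. This holds for every $\beta$ and every initial state (Theorem \ref{counter}). Thus the one period of memory in \cite{BD,JN} cannot be replaced by a clock.
\end{itemize}

Our approach comes from the work of Hamad\`ene and Mu \cite{HM} on stochastic differential games, which builds on Hamad\`ene, Lepeltier and Peng \cite{HLP}. Their approximating generators converge only weakly, and domination of the transition laws upgrades this to pointwise convergence of the value functions. The discrete-time form of this fact is also used in \cite{NR}. To identify the limit, Hamad\`ene and Mu assume that the static game has an equilibrium payoff which depends continuously on its parameters. A general game has no such selection. We observe that continuity is needed only at almost every state, along a family of continuation values which domination makes compact. Because this family is compact, one small random perturbation of the payoffs avoids the discontinuities for all its members at once. This use of a fixed irregular perturbation is in the spirit of \cite{GG}.

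Section 2 gives the assumptions. Section 3 links the dynamic game with one-shot games and proves existence for a class of payoffs which we call regular. Section 4 shows that regular payoffs are generic, in three stages: (i) a random one-shot game is unlikely to be near a discontinuity; (ii) independent perturbations on many small sets of states make the failure probability exponentially small; (iii) a union bound over a finite net handles all continuation values. Section 5 contains the counterexample, which relies only on Proposition \ref{verif}.

\section{Setting of the problem}

Let $S$ be a Polish space, let $A_1,\dots,A_N$ be compact metric spaces, and put $A=\prod_iA_i$. We write $\mathcal P(A_i)$ for the probability measures on $A_i$ with the weak topology, and $\Delta=\prod_i\mathcal P(A_i)$. The norm $|\cdot|$ is Euclidean.

Let $G=C(A;\R^N)$ with the supremum norm $\|\cdot\|$. An element $g$ of $G$ is a \emph{one-shot game}. For $x\in\Delta$ we set $g[x]=\int g\,d(x_1\otimes\dots\otimes x_N)$, which is continuous in $(g,x)$. We denote by $\NE(g)\subset\Delta$ the set of mixed Nash equilibria of $g$, and put
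\[
\Pi(g)=\{g[x]:x\in\NE(g)\}.
\]
Both sets are nonempty and compact, and both correspondences have closed graphs. This is a consequence of the Kakutani--Fan--Glicksberg theorem \cite{Gl}, which we shall use again: a correspondence from a nonempty compact convex subset of a locally convex Hausdorff space into itself has a fixed point if it has a closed graph and nonempty convex values.

\medskip
\noindent\textbf{Assumption (A1)}: Domination condition.
\begin{enumerate}
\item[(i)] There are a probability measure $\mu$ on $S$ and a Borel function $\rho$ such that $q(dy|s,a)=\rho(s,a,y)\mu(dy)$ for all $(s,a)$.
\item[(ii)] For each $s$, the map $a\mapsto\rho(s,a,\cdot)$ is continuous from $A$ into $L^1(\mu)$.
\end{enumerate}
Assumption (A1) is in force throughout. Part (ii) is automatic when $A$ is finite. We write $S_*$ for the countable set of atoms of $\mu$, and $\mu_0$ for the restriction of $\mu$ to $S\setminus S_*$, which is atomless.

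A \emph{payoff function} is a bounded Borel map $u:S\to G$. For $v\in L^\infty(\mu;\R^N)$, the continuation value $Qv:S\to G$ is the bounded Borel map
\[
Qv(s)(a)=\int v(y)\rho(s,a,y)\mu(dy).
\]
The next assumption is needed only for smooth payoffs. Here $k\in\{1,2,\dots,\infty\}$.

\medskip
\noindent\textbf{Assumption (A2)$_k$}: Smooth transitions. The set $A$ is finite, $S$ is a finite disjoint union of copies of $[0,1]^m$, and $\mu$ is the normalized Lebesgue measure. For each finite $j\le k$, the set $\{Qv:\|v\|_\infty\le1\}$ is bounded in $C^{j+1}(S;G)$.

\medskip
The last requirement holds, for instance, if $\rho$ is of class $C^{k+1}$ in $(s,y)$.

A strategy of player $i$ is a sequence of Borel maps from the histories $(s_0,a_0,\dots,s_t)$ to $\mathcal P(A_i)$. Deviations may be arbitrary strategies. A Markov profile is a sequence of Borel maps $\sigma_t:S\to\Delta$, and it is stationary if $\sigma_t$ does not depend on $t$. A \emph{stationary equilibrium} is a stationary profile which is a NEP at every state. Such a profile is subgame perfect.

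Finally, a Borel subset $E$ of a Fr\'echet space $\cU$ is \emph{prevalent} \cite{HSY} if there is a random element $\xi$ of $\cU$, with compactly supported law, such that $\bP(u+\xi\in E)=1$ for every $u\in\cU$. In finite dimension this means that the complement of $E$ is Lebesgue null.

\section{The stochastic game and one-shot games}

We begin with the passage from weak to strong convergence. Let $\cV_R$ be the closed ball of radius $R$ in $L^\infty(\mu;\R^N)$. In the weak$^*$ topology it is compact and metrizable.

\begin{lemma}\label{dom}
If $v_l\to v$ in $\cV_R$, then $\|Qv_l(s)-Qv(s)\|\to0$ for every $s\in S$. Consequently $\cK_R=\{Qv:v\in\cV_R\}$ is compact in $L^1(\mu;G)$.
\end{lemma}

\begin{proof}
By (A1), the set $\{\rho(s,a,\cdot):a\in A\}$ is compact in $L^1(\mu)$. A bounded weak$^*$ convergent sequence converges uniformly on compact subsets of $L^1(\mu)$, which gives the first claim. By dominated convergence, $Q$ is then continuous from $\cV_R$ into $L^1(\mu;G)$.
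\end{proof}

The next proposition is the usual verification theorem, together with a converse.

\begin{proposition}\label{verif}
Let $u$ be a payoff function and $\beta\in(0,1)$.
\begin{enumerate}
\item[(i)] Let $v:S\to\R^N$ be bounded and Borel, let $\sigma:S\to\Delta$ be Borel, and put $g_s=u(s)+\beta Qv(s)$. If $\sigma(s)\in\NE(g_s)$ and $v(s)=g_s[\sigma(s)]$ for all $s$, then $\sigma$ is a stationary equilibrium.
\item[(ii)] Assume that $A$ is finite and $\rho>0$. Let $(\sigma_t)$ be a Markov profile, let $V_t(s)$ be its payoff vector from date $t$ and state $s$, discounted to date $t$, and put $g_{t,s}=u(s)+\beta QV_{t+1}(s)$. Then $V_t(s)=g_{t,s}[\sigma_t(s)]$. If the profile is a NEP at some state, then $\sigma_t(s)\in\NE(g_{t,s})$ for every $t\ge1$ and $\mu$-a.e.\ $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let the players other than $i$ follow $\sigma$. For any strategy of player $i$,
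\begin{equation}\label{onestep}
\bE\big[u^i(s_t,a_t)+\beta v^i(s_{t+1})\,\big|\,s_0,a_0,\dots,s_t\big]\le v^i(s_t),
\end{equation}
with equality if she also follows $\sigma$. Multiplying by $\beta^t$ and summing, we see that her payoff is at most $v^i(s_0)$, and equals $v^i(s_0)$ under $\sigma$.

(ii) The identity follows from the Markov property. Let player $i$ deviate at date $t$ only, to a Borel best reply against $\sigma_t(s)$ in $g_{t,s}$. If $r(s)\ge0$ is her gain in that one-shot game, her total gain is $\beta^t\bE[r(s_t)]$, which must vanish. For $t\ge1$ the law of $s_t$ is equivalent to $\mu$, so $r=0$ $\mu$-a.e.
\end{proof}

We now select, in every one-shot game, an equilibrium whose payoff vector has the largest norm. By the measurable maximum theorem \cite[Theorem 18.19]{AB}, there is a Borel map $x^*:G\to\Delta$ with $x^*(g)\in\NE(g)$ such that $\psi(g):=g[x^*(g)]$ satisfies
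\[
|\psi(g)|=\max\{|p|:p\in\Pi(g)\}.
\]
When $A$ is finite these conditions are semialgebraic, and we take $x^*$ semialgebraic. A semialgebraic map is continuous outside a set of lower dimension. Hence, for finite $A$,
\begin{equation}\label{poly}
\psi\text{ is continuous outside the zero set $Z$ of a nonzero polynomial $H$ on }G.
\end{equation}
See \cite[Chapters 3 and 6]{vdD} for both facts. The following notion takes the place of the continuity assumption of \cite{HM}.

\begin{definition}
A payoff function $u$ is \emph{regular} if, for every $v\in L^\infty(\mu;\R^N)$, the map $\psi$ is continuous at $u(s)+Qv(s)$ for $\mu_0$-a.e.\ $s$.
\end{definition}

The null set may depend on $v$.

\begin{theorem}\label{regular}
If $u$ is regular, then for every $\beta\in(0,1)$ there is a pair $(v,\sigma)$ as in Proposition \ref{verif}(i). In particular, the game has a stationary equilibrium.
\end{theorem}

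\begin{proof}
Let $R=\sup_s\|u(s)\|/(1-\beta)$. The set $\cV_R\times\Delta^{S_*}$ is convex, compact and metrizable. For $(v,\tau)$ in this set, put $g_s=u(s)+\beta Qv(s)$ and
\[
\sigma(s)=\begin{cases}x^*(g_s),&s\notin S_*,\\ \tau(s),&s\in S_*,\end{cases}
\qquad v'(s)=g_s[\sigma(s)].
\]
Then $|v'|\le R$. Suppose that $(v_l,\tau_l)\to(v,\tau)$. By Lemma \ref{dom}, the corresponding one-shot games converge at every state. Hence $v'_l\to v'$ on $S_*$. Regularity, applied to $\beta v$, gives $v_l'\to v'$ $\mu_0$-a.e. Thus $(v,\tau)\mapsto v'\in\cV_R$ is continuous.

Associate with $(v,\tau)$ all pairs $(v',\tau')$ such that, for every $s\in S_*$ and every $i$, $\tau'_i(s)$ is a best reply against $\tau(s)$ in $g_s$. This correspondence has a closed graph and nonempty convex values, so it has a fixed point. At that point $\sigma(s)\in\NE(g_s)$ for every $s$. Moreover $v'=v$ $\mu$-a.e., so $Qv'=Qv$ everywhere. The pair $(v',\sigma)$ is as required.
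\end{proof}

It remains to find regular payoff functions.

\section{Generic existence of stationary equilibria}

\subsection{Perturbation of one-shot games}

Let $B(g,r)$ denote an open ball. The discontinuity set of $\psi$ is the increasing union of the closed sets
\[
\Sigma_n=\{g\in G:\ \diam\psi(B(g,r))\ge1/n\text{ for all }r>0\},\qquad n\ge1.
\]
We show that a small random perturbation is likely to keep a game away from $\Sigma_n$. For finite action sets, the estimate is uniform in the game and in the scale.

\begin{lemma}\label{finite}
Let $A$ be finite and $\eps>0$. There is $\eta_0>0$ such that, for all $g\in G$, $\delta>0$ and $n\ge1$, a uniform random element $\zeta$ of $B(0,\delta)$ satisfies
\[
\bP\big(\dist(g+\zeta,\Sigma_n)\le\eta_0\delta\big)\le\eps.
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the compact set of polynomials on $G$ with degree at most $\deg H$ and supremum norm $1$ on $B(0,2)$. They have a common Lipschitz constant $C$ on this ball. A multiple $h$ of $z\mapsto H(g+\delta z)$ belongs to $\mathcal H$. By \eqref{poly} we have $\Sigma_n\subset Z$. So, for $\eta_0\le1$, the event in question implies $|h(\zeta/\delta)|\le C\eta_0$.

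The law of $\zeta/\delta$ does not depend on $\delta$. The functions $h\mapsto\bP(|h(\zeta/\delta)|\le t)$ are upper semicontinuous on $\mathcal H$ and decrease to $0$ as $t\downarrow0$. By Dini's theorem the convergence is uniform, which gives $\eta_0$.
\end{proof}

For compact action sets we reduce the problem to finite games. We use the following consequence of Harsanyi's theorem (\cite{Ha}; see \cite[Sections 2.5--2.6]{vD}). For Lebesgue-almost every finite game $\gamma$ with given action sets, and every $x\in\NE(\gamma)$, there is a continuous map $e$ defined near $\gamma$ with $e(\gamma)=x$ and $e(\gamma')\in\NE(\gamma')$.

\begin{lemma}\label{compact}
Let $\mathcal C\subset G$ be compact, $n\ge1$ and $\eps,\delta>0$. There are $\eta>0$ and a random element $\zeta$ of a finite-dimensional subspace of $G$, with $\|\zeta\|\le8N\delta$, such that
\[
\bP\big(\dist(g+\zeta,\Sigma_n)\le\eta\big)\le\eps\qquad\text{for all }g\in\mathcal C.
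\]
\end{lemma}

\begin{proof}
Give $A$ the maximum metric. By equicontinuity, there is $\theta>0$ such that every $g\in\mathcal C$ varies by at most $\delta$ between points at distance at most $\theta$. Let $F_i$ be a finite $\theta$-net of $A_i$. Put $F=\prod_iF_i$, and let $G_F$ be the space of games with action sets $F_i$.

\medskip
\noindent\textbf{Step 1}: Stable finite games.

For $r>0$, let $E_r$ be the set of $\gamma\in G_F$ with the following property. There is a continuous selection $e(\gamma')\in\NE(\gamma')$ on $B(\gamma,r)$ such that the set
\begin{equation}\label{T}
T=\Big\{p\in\bigcup_{\gamma'\in B(\gamma,r)}\Pi(\gamma'):\ |p|\ge\inf_{\gamma'\in B(\gamma,r)}\big|\gamma'[e(\gamma')]\big|\Big\}
\end{equation}
has diameter at most $1/(2n)$. The sets $E_r$ increase as $r$ decreases, and $E_{2r}$ lies in the interior of $E_r$. We claim that almost every $\gamma$ belongs to some $E_r$.

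For a constant vector $z\in\R^N$ we have $\Pi(\gamma+z)=\Pi(\gamma)+z$. The convex function $z\mapsto\max_{p\in\Pi(\gamma)}|p+z|^2$ is differentiable a.e. Where it is differentiable, its gradient is $2(p+z)$ for each maximizer $p$, so the maximizer is unique. By Fubini's theorem, for a.e.\ $\gamma$ the set $\Pi(\gamma)$ has a unique point $p^*$ of largest norm. For a.e.\ such $\gamma$, Harsanyi's theorem gives a continuous selection $e$ with $\gamma[e(\gamma)]=p^*$. As $r\downarrow0$, every limit point of elements of $T$ lies in $\Pi(\gamma)$ and has norm at least $|p^*|$, so it equals $p^*$. Hence $\diam T\to0$, which proves the claim.

Let $w$ be uniform on the ball $B(0,\delta)$ of $G_F$. The laws of $g|_F+w$, $g\in\mathcal C$, have uniformly bounded densities and are carried by one bounded set. We can therefore fix $r>0$ such that
\begin{equation}\label{Er}
\bP\big(g|_F+w\in\operatorname{int}E_r\big)\ge1-\eps\qquad\text{for all }g\in\mathcal C.
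\end{equation}

\noindent\textbf{Step 2}: The perturbation.

Let $(\chi_{i,f})_{f\in F_i}$ be a continuous partition of unity on $A_i$ with $\chi_{i,f}(f)=1$. Extend $w$ to $A$ by
\[
\tilde w(a)=\sum_{f\in F}w(f)\prod_i\chi_{i,f_i}(a^i),
\]
so that $\|\tilde w\|\le\delta$. Put $\kappa=\min\{\delta,r/(6N)\}$. The functions $g+\tilde w$, with $g\in\mathcal C$ and $\|w\|\le\delta$, are equicontinuous. Choose $\theta'>0$ such that they vary by at most $\kappa$ between points at distance at most $\theta'$, and such that distinct points of each $F_i$ are more than $2\theta'$ apart. Define
\[
d_i(a^i)=7\delta\min\{1,\dist(a^i,F_i)/\theta'\},\qquad \zeta^i(a)=\tilde w^i(a)-d_i(a^i).
\]
Then $\|\zeta\|\le8N\delta$. The set $U_i=\{d_i\le3\kappa\}$ is a disjoint union of compact sets $U_{i,f}$, $f\in F_i$, where $f\in U_{i,f}\subset B(f,\theta')$.

\medskip
\noindent\textbf{Step 3}: Equilibria of the perturbed game.

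Fix $g\in\mathcal C$ and a value of $w$ for which $\gamma:=g|_F+w\in E_r$. Let $e$ and $T$ be as in \eqref{T}. We show that
\begin{equation}\label{inT}
\psi(g')\in T\qquad\text{whenever }\|g'-g-\zeta\|\le\kappa.
\end{equation}

In the game $g'$, an action $a^i\notin U_i$ is strictly dominated by a nearest point of $F_i$. Indeed, if their distance is at least $\theta'$, switching gains at least $7\delta-\delta-2\delta-2\kappa>0$. Otherwise it gains at least $d_i(a^i)-\kappa-2\kappa>0$.

For $\lambda=(\lambda_{i,f})\in\prod_{i,f}\mathcal P(U_{i,f})$, define $\gamma^\lambda\in G_F$ by
\[
\gamma^\lambda(f_1,\dots,f_N)=g'[(\lambda_{1,f_1},\dots,\lambda_{N,f_N})].
\]
We have $\|\gamma^\lambda-\gamma\|\le2\kappa+3\kappa\sqrt N<r$. Every $x\in\NE(g')$ is carried by the sets $U_i$, so it can be written $x_i=\sum_fy_i(f)\lambda_{i,f}$. Then $y\in\NE(\gamma^\lambda)$, with the same payoff. Hence
\begin{equation}\label{upper}
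\Pi(g')\subset\bigcup_{\gamma'\in B(\gamma,r)}\Pi(\gamma').
\end{equation}

Conversely, put $x_i(\lambda)=\sum_fe_i(\gamma^\lambda)(f)\lambda_{i,f}$, which is continuous in $\lambda$. Associate with $\lambda$ all $\lambda'$ such that each $\lambda'_{i,f}$ maximizes, over $\mathcal P(U_{i,f})$, the payoff of player $i$ against $x(\lambda)$ in $g'$. The Kakutani--Fan--Glicksberg theorem gives a fixed point $\lambda$. There, the best payoff of player $i$ within $U_{i,f}$ equals the payoff of the action $f$ against $e(\gamma^\lambda)$ in $\gamma^\lambda$. Since $e(\gamma^\lambda)\in\NE(\gamma^\lambda)$ and the actions outside $U_i$ are dominated, $x(\lambda)\in\NE(g')$. Therefore $|\psi(g')|\ge|\gamma^\lambda[e(\gamma^\lambda)]|$. Together with \eqref{upper}, this proves \eqref{inT}.

As $\diam T<1/n$, \eqref{inT} shows that $B(g+\zeta,\kappa)$ does not meet $\Sigma_n$. By \eqref{Er}, the lemma holds with $\eta=\kappa/2$.
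\end{proof}

\subsection{The main result}

\begin{theorem}\label{main}
Assume (A1).
\begin{enumerate}
\item[(i)] Let $\cU$ be the space of bounded Borel maps, or of bounded continuous maps, from $S$ to $G$, with the supremum norm. The regular payoff functions form a dense $G_\delta$ subset of $\cU$.
\item[(ii)] If $A$ is finite, this subset is also prevalent.
\item[(iii)] Under (A2)$_k$, the regular payoff functions form a dense and prevalent $G_\delta$ subset of $\cU=C^k(S;G)$.
\end{enumerate}
For each of these payoff functions and every $\beta\in(0,1)$, the game has a stationary equilibrium.
\end{theorem}

\begin{proof}
The last assertion is Theorem \ref{regular}. We prove the others in five steps.

\medskip
\noindent\textbf{Step 1}: The regular payoff functions form a $G_\delta$ set.

For $n\ge1$, let
\[
O_n=\big\{u\in\cU:\ \mu_0(u+Qv\in\Sigma_n)<1/n\ \text{ for all }v\in\cV_n\big\}.
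\]
These sets decrease, and their intersection is the set of regular elements of $\cU$. Suppose that $u_l\to u$, and that $\mu_0(u_l+Qv_l\in\Sigma_n)\ge1/n$ with $v_l\in\cV_n$. Along a subsequence, $v_l\to v$ in $\cV_n$. By Lemma \ref{dom}, $u_l+Qv_l\to u+Qv$ pointwise. Since $\Sigma_n$ is closed, Fatou's lemma gives $\mu_0(u+Qv\in\Sigma_n)\ge1/n$. Hence $O_n$ is open.

\medskip
\noindent\textbf{Step 2}: An estimate for all continuation values at once.

Fix $n$ and $u\in\cU$, and put $\eps=1/(6n)$. Suppose that a bounded random element $\zeta$ of $G$ and a number $\eta>0$ satisfy
\begin{equation}\label{hyp}
\int\bP\big(\dist(u(s)+c(s)+\zeta,\Sigma_n)\le\eta\big)\,\mu_0(ds)\le2\eps\qquad\text{for all }c\in\cK_n.
\end{equation}
By Lemma \ref{dom}, $\cK_n$ has a finite $\eps\eta$-net $c_1,\dots,c_M\in\cK_n$ for the norm of $L^1(\mu;G)$.

Let $B_1,\dots,B_L$ be Borel sets, and let $\varphi_1,\dots,\varphi_L:S\to[0,1]$ be continuous functions with disjoint supports (smooth in case (iii)), such that
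\begin{equation}\label{cells}
\varphi_l=1\text{ on }B_l,\qquad\mu_0(B_l)\le1/L,\qquad\mu_0\Big(S\setminus\bigcup_lB_l\Big)\le\eps.
\end{equation}
Put $\xi=\sum_l\varphi_l\zeta_l$, where the $\zeta_l$ are independent copies of $\zeta$. We claim that
\begin{equation}\label{key}
\bP(u+\xi\notin O_n)\le M\exp(-2\eps^2L).
\end{equation}

For $p\le M$, consider
\[
Y_p=\sum_{l=1}^L\mu_0\big\{s\in B_l:\ \dist(u(s)+c_p(s)+\zeta_l,\Sigma_n)\le\eta\big\}.
\]
This is a sum of $L$ independent variables with values in $[0,1/L]$, and $\bE Y_p\le2\eps$ by \eqref{hyp}. Hoeffding's inequality gives $\bP(Y_p>3\eps)\le\exp(-2\eps^2L)$.

Suppose that $Y_p\le3\eps$ for every $p$, and let $c\in\cK_n$. By Markov's inequality, there is $p$ with $\mu(\|c-c_p\|>\eta)\le\eps$. A state at which $u+\xi+c\in\Sigma_n$ lies in this exceptional set, or lies outside $\bigcup_lB_l$, or is counted in $Y_p$. Hence
\[
\mu_0(u+\xi+c\in\Sigma_n)\le5\eps<1/n.
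\]
So $u+\xi\in O_n$, and \eqref{key} follows.

In cases (i) and (ii), \eqref{cells} can be met for every $L$. Split $S$ into $L$ sets of equal $\mu_0$-measure, take large compact subsets $B_l$ of them, and apply Urysohn's lemma.

\medskip
\noindent\textbf{Step 3}: Proof of (i).

Fix $u\in\cU$, $n\ge1$ and $\delta>0$. By Lemma \ref{dom}, the laws under $\mu$ of the maps $u+c$, $c\in\cK_n$, form a compact set of probability measures on the Polish space $G$. By Prokhorov's theorem, there is a compact set $\mathcal C\subset G$ with $\mu(u+c\notin\mathcal C)\le\eps$ for all $c\in\cK_n$. Lemma \ref{compact} then gives $\zeta$ and $\eta$ satisfying \eqref{hyp}.

The number $M$ is now fixed, so the right side of \eqref{key} is less than $1$ for large $L$. Thus $O_n$ contains a point within distance $8N\delta$ of $u$. Each $O_n$ is therefore open and dense, and Baire's theorem gives (i).

\medskip
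\noindent\textbf{Step 4}: Perturbations which do not depend on $u$.

Let $A$ be finite and fix $n$. Put $j=0$ in case (ii) and $j=\min\{k,n\}$ in case (iii). We construct a random element $\xi_n$ of a finite-dimensional subspace of $\cU$ such that
\begin{equation}\label{xin}
\|\xi_n\|_{C^j}\le2^{-n}\qquad\text{and}\qquad\bP(u+\xi_n\notin O_n)\le1/n\quad\text{for all }u\in\cU.
\end{equation}
Take $\zeta$ uniform on $B(0,\delta)$, and $\eta=\eta_0\delta$ as in Lemma \ref{finite}. Then \eqref{hyp} holds for every $u$ and every $\delta>0$. In case (ii) it suffices to take $\delta=2^{-n}$ and then $L$ large in \eqref{key}.

In case (iii), divide $S$ into cubes of side $1/\ell$. Their number $L$ is a fixed multiple of $\ell^m$. Let $B_l$ be the concentric subcubes of relative volume $1-\eps$, and let the $\varphi_l$ be rescaled copies of one smooth cutoff function. Then $\|\xi\|_{C^j}\le C_1\ell^j\delta$, and we take $\delta=2^{-n}C_1^{-1}\ell^{-j}$. Here and below, the constants do not depend on $\ell$.

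By the Kolmogorov--Tikhomirov estimate \cite{KT}, a bounded subset of $C^{j+1}([0,1]^m)$ has, for $0<t\le1$, a $t$-net in the supremum norm with at most $\exp(Ct^{-m/(j+1)})$ points. By (A2)$_k$, for large $\ell$ we can therefore choose the net in Step 2 with
\[
\log M\le C_2(\eps\eta_0\delta)^{-m/(j+1)}=C_3\,\ell^{mj/(j+1)}=o(L).
\]
So the right side of \eqref{key} tends to $0$ as $\ell\to\infty$. This gives \eqref{xin}.

\medskip
\noindent\textbf{Step 5}: Proof of (ii) and (iii).

Take the $\xi_n$ independent, fix $n_0$, and let $\xi=\sum_{n\ge n_0}\xi_n$. By \eqref{xin}, the series converges in $\cU$ and its sum lies in a fixed compact set. Conditioning on all the terms but one, we obtain, for $u\in\cU$ and $n'\ge\max\{n,n_0\}$,
\[
\bP(u+\xi\notin O_n)\le\bP(u+\xi\notin O_{n'})\le1/n'.
\]
Letting $n'\to\infty$ shows that $u+\xi$ is regular a.s. This is prevalence. Density follows because $\xi\to0$ in $\cU$ as $n_0\to\infty$.
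\end{proof}

\begin{remark}
For infinite action sets, the perturbations of Lemma \ref{compact} are only continuous in the actions. The theorem makes no claim of genericity within a structured class, such as payoffs which are concave in each player's own action.
\end{remark}

\noindent\textbf{Extension}: Long-run average payoffs. Suppose that $\rho\ge\alpha$ for some $\alpha\in(0,1)$, and let $u$ be regular. The transition law $q'=(q-\alpha\mu)/(1-\alpha)$ satisfies (A1). Its continuation operator is $Q'v=Q(v-\alpha\bar v)/(1-\alpha)$, where $\bar v=\int v\,d\mu$. So $u$ is regular for $q'$ as well. Theorem \ref{regular}, applied to $q'$ with $\beta=1-\alpha$, gives a bounded $v$ and a stationary $\sigma$ such that $\sigma(s)$ is an equilibrium of $u(s)+Qv(s)$ with payoff $v(s)+\alpha\bar v$.

Under $q$, inequality \eqref{onestep} then holds with $\beta=1$ and right side $v^i(s_t)+\alpha\bar v^i$. Averaging over $t$, we find that $\sigma$ is a NEP at every state for the long-run average payoff.

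\section{A game without Markov equilibria}

We now show that existence can fail when the payoff function is not regular, even if the strategies may depend on the date. The main gadget is a player who tries to guess the action of another. Harris, Reny and Robson \cite{HRR} used such a player to show the need for public randomization in games with continuous actions. As in \cite{LM}, the obstruction is a nonconvex set of one-shot equilibrium payoffs. The new ingredient is a transition law which doubles frequencies at each date.

Let $S=[0,1]\times\{1,2,3\}$, and let $\mu$ be the uniform probability measure on $S$. For a bounded Borel function $V:S\to\R$, put $\bar V=\int V\,d\mu$ and
\begin{gather*}
c_n(V)=\int_0^1\big(V(y,1)-V(y,2)\big)\sin(n\pi y)\,dy\quad(n\ge1),\qquad
d(V)=\int_0^1V(y,3)\sin(2\pi y)\,dy,\\
KV(z)=d(V)\sin(\pi z)+\sum_{n\ge1}4^{-n}c_n(V)\sin(2n\pi z),\qquad z\in\R.
\end{gather*}
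The functionals $c_n$ and $d$ vanish on constants. The function $KV$ is odd, $2$-periodic and real-analytic. It vanishes identically only if $d(V)$ and all the $c_n(V)$ vanish. We also have $|KV|\le2\|V\|_\infty$ and $|c_1(V)|\le2\|V\|_\infty$.

Player 1 chooses $a\in\{-1,1\}$ and player 2 chooses $b\in\{-1,1\}$. Fix $0<\eps\le1/20$. The payoffs and transitions are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{state }s&u^1&u^2&\int V\,dq(\cdot\,|s,a,b)\\ \hline
(z,1)&b&ab-\tfrac12&\bar V+\eps a\,KV(z)\\
(z,2)&0&0&\bar V+\eps a\,KV(z)\\
(z,3)&\mathbf 1_{\{b=1\}}\sin(2\pi z)&0&\bar V-\eps\mathbf 1_{\{b=1\}}c_1(V)
\end{array}
\]
The last column defines measures of total mass one, whose densities with respect to $\mu$ satisfy $|\rho-1|\le3\eps$. So they are probability measures, and (A1) holds. On each component of $S$, the payoffs and the densities are real-analytic in the current and next states.

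\begin{theorem}\label{counter}
For every $\beta\in(0,1)$ and every initial state, this game has no NEP in Markov strategies.
\end{theorem}

\begin{proof}
Suppose that $(\sigma_t)$ is such a NEP. Let $V_t=(V^1_t,V^2_t)$ be as in Proposition \ref{verif}(ii), and put
\[
f_t=\beta\eps KV^1_{t+1},\qquad h_t=\beta\eps KV^2_{t+1},\qquad t\ge0.
\]

\noindent\textbf{Step 1}: The one-shot games.

Up to the constant vector $\beta(\bar V^1_{t+1},\bar V^2_{t+1})$, the payoffs in the one-shot game at date $t$ are
\begin{align*}
&\big(b+af_t(z),\ ab-\tfrac12+ah_t(z)\big)&&\text{at }(z,1),\\
&\big(af_t(z),\ ah_t(z)\big)&&\text{at }(z,2),\\
&\mathbf 1_{\{b=1\}}\big(\sin(2\pi z)-\beta\eps c_1(V^1_{t+1}),\ -\beta\eps c_1(V^2_{t+1})\big)&&\text{at }(z,3).
\end{align*}
Let $\omega=\sup_{t,i}\|V^i_t-\beta\bar V^i_{t+1}\|_\infty$, which is finite. Since $K$ and $c_1$ vanish on constants, these formulas give $\omega\le\frac32+2\eps\omega$. Hence $\omega\le2$ and $|h_t|\le4\eps\le\frac15$.

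Let $\alpha_t(z)$ and $\gamma_t(z)$ be the means of $a$ and $b$ under $\sigma_t(z,1)$, and let $\alpha'_t(z)$ be the mean of $a$ under $\sigma_t(z,2)$. By Proposition \ref{verif}(ii), for $t\ge1$ and a.e.\ $z$,
\begin{equation}\label{br}
\alpha_t=\alpha'_t=\sgn f_t\ \text{ where }f_t\ne0,\qquad\gamma_t=\sgn\alpha_t\ \text{ where }\alpha_t\ne0.
\end{equation}
In particular $\alpha_tf_t=\alpha_t'f_t$ and $\alpha_t\gamma_t=|\alpha_t|$. It follows that, for a.e.\ $z$,
\begin{align}
V^1_t(z,1)-V^1_t(z,2)&=\gamma_t(z),\label{V1}\\
V^2_t(z,1)-V^2_t(z,2)&=|\alpha_t(z)|-\tfrac12+(\alpha_t(z)-\alpha'_t(z))h_t(z).\label{V2}
\end{align}
At almost every state $(z,3)$, player 2 chooses $b=-1$ if $c_1(V^2_{t+1})>0$, and $b=1$ if $c_1(V^2_{t+1})<0$. Thus, for $t\ge1$,
\begin{equation}\label{alarm}
c_1(V^2_{t+1})>0\ \Rightarrow\ d(V^1_t)=0,\qquad c_1(V^2_{t+1})<0\ \Rightarrow\ d(V^1_t)=\tfrac12.
\end{equation}

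\noindent\textbf{Step 2}: If $t\ge1$ and $f_t\not\equiv0$, then $f_{t-1}\not\equiv0$ and $c_1(V^2_t)>0$.

Being analytic, $f_t$ has finitely many zeros in $[0,1]$. So \eqref{br} gives $\alpha_t=\alpha'_t=\gamma_t=\sgn f_t\in\{-1,1\}$ a.e. By \eqref{V1},
\begin{equation}\label{coef}
c_n(V^1_t)=\int_0^1\sgn f_t(y)\,\sin(n\pi y)\,dy.
\end{equation}
The sine system is complete in $L^2(0,1)$, so these numbers do not all vanish. Hence $f_{t-1}\not\equiv0$. The right side of \eqref{V2} equals $\frac12$, so $c_1(V^2_t)>0$.

\medskip
\noindent\textbf{Step 3}: No $f_t$ vanishes identically.

Let $t\ge2$ and suppose that $f_{t-1}\equiv0$. Then all the $c_n(V^1_t)$ vanish, so $\gamma_t=0$ a.e.\ by \eqref{V1}. By \eqref{br}, $\alpha_t=0$ a.e. The right side of \eqref{V2} is then at most $-\frac12+\frac15$, so $c_1(V^2_t)<0$. By \eqref{alarm}, $d(V^1_{t-1})=\frac12$, and therefore $f_{t-2}\not\equiv0$.

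Thus two consecutive functions $f_t$ cannot both vanish identically. In particular $f_t\not\equiv0$ for arbitrarily large $t$, and Step 2 extends this to every $t\ge0$.

\medskip
\noindent\textbf{Step 4}: The frequencies double.

By Steps 2 and 3 and \eqref{alarm}, we have $d(V^1_t)=0$ for all $t\ge1$. With \eqref{coef}, this gives
\begin{equation}\label{double}
f_{t-1}(z)=\beta\eps\sum_{n\ge1}4^{-n}\Big(\int_0^1\sgn f_t(y)\,\sin(n\pi y)\,dy\Big)\sin(2n\pi z),\qquad t\ge1.
\end{equation}
Suppose that, for some integer $p\ge1$, all the $f_t$ have period $2/p$. This holds for $p=1$. Each $\sgn f_t$ is then odd and has period $2/p$, so the integral in \eqref{double} vanishes unless $p$ divides $n$. By \eqref{double}, all the $f_t$ have period $2/(2p)$.

By induction, the continuous function $f_0$ has arbitrarily small periods, so it is constant. Since it is odd, $f_0\equiv0$. This contradicts Step 3.
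\end{proof}

\begin{remark}
The state space can be made connected if one asks only for continuous data. Place the three components at $[0,1]$, $[2,3]$ and $[4,5]$ in $S=[0,5]$, let $\mu$ be uniform, and keep the same functionals $c_n$ and $d$. For current states in the two gaps, define the payoffs and transitions by linear interpolation. The densities are positive. They are also jointly continuous, because the weights in $c_n$ and $d$ vanish at the endpoints. The proof is unchanged.
\end{remark}

\begin{remark}
The game of Theorem \ref{counter} satisfies (A2)$_\infty$. By Theorem \ref{main}(iii), an arbitrarily small $C^\infty$ change of its payoffs produces a game which has a stationary equilibrium for every discount factor.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AB} C. D. Aliprantis and K. C. Border, \emph{Infinite Dimensional Analysis}, 3rd ed., Springer, 2006.
\bibitem{BD} P. Barelli and J. Duggan, A note on semi-Markov perfect equilibria in discounted stochastic games, \emph{J. Econom. Theory} 151 (2014).
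\bibitem{Ch} S. K. Chakrabarti, Markov equilibria in discounted stochastic games, \emph{J. Econom. Theory} 85 (1999).
\bibitem{vD} E. van Damme, \emph{Stability and Perfection of Nash Equilibria}, 2nd ed., Springer, 1991.
\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
\bibitem{Du} J. Duggan, Noisy stochastic games, \emph{Econometrica} 80 (2012).
\bibitem{Fe} A. Federgruen, On $N$-person stochastic games with denumerable state space, \emph{Adv. Appl. Probab.} 10 (1978).
\bibitem{Fi} A. M. Fink, Equilibrium in a stochastic $n$-person game, \emph{J. Sci. Hiroshima Univ. Ser. A-I} 28 (1964).
\bibitem{GG} L. Galeati and M. Gubinelli, Noiseless regularisation by noise, \emph{Rev. Mat. Iberoam.} 38 (2022).
\bibitem{Gl} I. L. Glicksberg, A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points, \emph{Proc. Amer. Math. Soc.} 3 (1952).
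\bibitem{HLP} S. Hamad\`ene, J.-P. Lepeltier and S. Peng, BSDEs with continuous coefficients and stochastic differential games, in \emph{Backward Stochastic Differential Equations}, Pitman Res. Notes Math. 364, 1997.
\bibitem{HM} S. Hamad\`ene and R. Mu, Existence of Nash equilibrium points for Markovian nonzero-sum stochastic differential games with unbounded coefficients, arXiv preprint (2013); \emph{Stochastics} 87 (2015).
\bibitem{HRR} C. Harris, P. Reny and A. Robson, The existence of subgame-perfect equilibrium in continuous games with almost perfect information: a case for public randomization, \emph{Econometrica} 63 (1995).
\bibitem{Ha} J. C. Harsanyi, Oddness of the number of equilibrium points: a new proof, \emph{Internat. J. Game Theory} 2 (1973).
\bibitem{HS} W. He and Y. Sun, Stationary Markov perfect equilibria in discounted stochastic games, \emph{J. Econom. Theory} 169 (2017).
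\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).
\bibitem{JN} A. Ja\'skiewicz and A. S. Nowak, Stationary almost Markov perfect equilibria in discounted stochastic games, \emph{Math. Oper. Res.} 41 (2016).
\bibitem{KT} A. N. Kolmogorov and V. M. Tikhomirov, $\eps$-entropy and $\eps$-capacity of sets in function spaces, \emph{Uspekhi Mat. Nauk} 14 (1959).
\bibitem{Le} Y. Levy, Discounted stochastic games with no stationary Nash equilibrium: two examples, \emph{Econometrica} 81 (2013).
\bibitem{LM} Y. J. Levy and A. McLennan, Corrigendum to ``Discounted stochastic games with no stationary Nash equilibrium: two examples'', \emph{Econometrica} 83 (2015).
\bibitem{MP} J.-F. Mertens and T. Parthasarathy, Equilibria for discounted stochastic games, in \emph{Stochastic Games and Applications}, Kluwer, 2003.
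\bibitem{No85} A. S. Nowak, Existence of equilibrium stationary strategies in discounted noncooperative stochastic games with uncountable state space, \emph{J. Optim. Theory Appl.} 45 (1985).
\bibitem{No03} A. S. Nowak, On a new class of nonzero-sum discounted stochastic games having stationary Nash equilibrium points, \emph{Internat. J. Game Theory} 32 (2003).
\bibitem{NR} A. S. Nowak and T. E. S. Raghavan, Existence of stationary correlated equilibria with symmetric information for discounted stochastic games, \emph{Math. Oper. Res.} 17 (1992).
\bibitem{Ri} U. Rieder, Equilibrium plans for non-zero-sum Markov games, in \emph{Game Theory and Related Topics}, North-Holland, 1979.
\bibitem{Sh} L. S. Shapley, Stochastic games, \emph{Proc. Nat. Acad. Sci. USA} 39 (1953).
\end{thebibliography}

\end{document}
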